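\documentclass[11pt,a4paper]{article}
\usepackage{amssymb,amsmath,amsthm}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\theoremstyle{definition}
\newtheorem{definition}{Definition}
\theoremstyle{remark}
\newtheorem{remark}{Remark}
\newtheorem{example}{Example}
\renewcommand{\labelenumi}{(\alph{enumi})}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fk}{\mathfrak{k}}
\newcommand{\fl}{\mathfrak{l}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\fs}{\mathfrak{s}}
\newcommand{\so}{\mathfrak{so}}
\newcommand{\su}{\mathfrak{su}}
\newcommand{\fu}{\mathfrak{u}}
\newcommand{\fsp}{\mathfrak{sp}}
\newcommand{\spin}{\mathfrak{spin}}
\newcommand{\hol}{\mathfrak{hol}}
\newcommand{\hh}{\boldsymbol{h}}
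\newcommand{\cP}{\mathcal{P}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\ad}{\mathrm{ad}}
\newcommand{\Ad}{\mathrm{Ad}}
\newcommand{\Id}{\mathrm{Id}}
\newcommand{\Sym}{\mathrm{Sym}}
\newcommand{\tr}{\mathrm{trace}}
\newcommand{\g}[2]{\langle #1,#2\rangle}

\begin{document}
\title{A Berger theorem for submanifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
To a submanifold $M$ of an arbitrary Riemannian manifold we attach the Lie algebra generated by the parallel translates of its second fundamental form. We prove that this is always a Riemannian holonomy algebra, and we determine the position of the tangent space in each irreducible factor. The non-generic factors which act transitively on spheres belong to complex, Lagrangian, associative, coassociative and Cayley geometry. The non-transitive ones belong to symmetric R-spaces, which gives a Berger--Simons criterion for parallel submanifolds. In this way we classify the submanifolds of a Euclidean space whose Gau{\ss} image lies in a proper totally geodesic submanifold of the Grassmannian. For an irreducible minimal submanifold of a Euclidean space we prove more: the holonomy group of $TM\oplus\bot M$ is the product of the tangent and the normal holonomy group, except precisely when $M$ is complex, special Lagrangian, associative, coassociative or Cayley.
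\end{abstract}

\section{Introduction}
Let $f:M^m\to N^n$ be an isometric immersion between Riemannian manifolds, with normal bundle $\bot f$, second fundamental form $h$ and shape operator $S$. Since only restricted holonomy groups will matter, we always take $M$ to be connected and simply connected. The bundle $f^*TN=TM\oplus\bot f$ carries the connection $\nabla^N$ and the \emph{split connection} $\nabla^{sp}:=\nabla^M\oplus\nabla^\bot$. In the notation of Jentsch~\cite{J}, the equations of Gau{\ss} and Weingarten read
\begin{equation}\label{eq:GW}
\nabla^N_x=\nabla^{sp}_x+\hh(x),\qquad \hh(x)(y+\xi):=h(x,y)-S_\xi x
\end{equation}
for $x,y\in T_pM$ and $\xi\in\bot_pf$.

\begin{definition}
$f$ is \emph{parallel} if $\nabla^{sp}h=0$. It is \emph{curvature invariant} if $R^N(x,y)z\in T_pM$ for all $p\in M$ and $x,y,z\in T_pM$.
\end{definition}

\begin{example}[Symmetric R-spaces]\label{ex:R}
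Let $\fs=\fk\oplus\fp$ be the Cartan decomposition of an irreducible symmetric space of compact type, with connected isotropy group $K$. If $0\neq v\in\fp$ satisfies $\ad(v)^3=-\ad(v)$, then $\Ad(K)v\subset\fp$ is called a (standard embedded) \emph{symmetric R-space}. It is a parallel submanifold, its tangent space at $v$ is $[\fk,v]$, and there $\hh(x)=[v,x]\in\fk\subset\so(\fp)$; see~\cite{Fe} and~\cite[Sec.~2.1]{J}.
\end{example}

Intrinsically, the theorem of Berger and Simons describes all special geometries at once. An irreducible manifold has generic holonomy, carries one of a few special structures, or is locally symmetric. Submanifold theory has well known counterparts to the last two classes, namely the calibrated submanifolds of Harvey and Lawson~\cite{HL} and the parallel submanifolds. The known holonomy theorems for submanifolds, however, do not produce this list. Those of Olmos~\cite{Ol} and of Console, Di~Scala and Olmos~\cite{CDO} concern the normal connection alone. Jentsch~\cite{J} studies the \emph{extrinsic holonomy}, i.e.\ that of $(f^*TN,\nabla^N)$, for parallel submanifolds of symmetric spaces, and shows that it is governed by the curvature of $N$ and the operators $\hh(x)$. For flat $N$ this holonomy is trivial. We therefore turn to the Lie algebra which the operators $\hh(x)$ generate, and we drop the assumption that $f$ is parallel.

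There are three main results:
\begin{itemize}
\item For every $f$ and every $N$, this Lie algebra is a product of algebras from Berger's list. Each factor determines a submanifold geometry, and the non-transitive factors correspond to symmetric R-spaces (Theorem~\ref{th:berger}).
\item We classify the submanifolds of $\R^n$ whose Gau{\ss} map is not full (Theorem~\ref{th:gauss}).
\item Among the minimal submanifolds of $\R^n$, we characterize the five classical calibrated geometries by the holonomy of $\nabla^{sp}$ alone (Theorem~\ref{th:minimal}).
\end{itemize}

\subsection{Overview}
Fix $o\in M$ and put $V:=T_{f(o)}N$, $W:=T_oM$ and $U:=\bot_of$. Let $\sigma$ be the reflection in the normal space, i.e.\ $\sigma=-\Id$ on $W$ and $\sigma=\Id$ on $U$. If $\sigma$ normalizes a subalgebra $\fg\subset\so(V)$, we write $\fg=\fg_+\oplus\fg_-$ for the splitting into the $\pm1$-eigenspaces of $\Ad(\sigma)$.

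\begin{definition}
Transport the operators $\hh(x)$, $x\in TM$, to $o$ by means of $\nabla^N$, along all curves in $M$. The Lie subalgebra $\fg(f)\subset\so(V)$ which they generate will be called the \emph{reflection Lie algebra} of $f$.
\end{definition}

The name refers to the identity $\nabla^N_x\sigma=2\,\hh(x)\sigma$ for the field of normal reflections. By construction, the extrinsic holonomy group normalizes $\fg(f)$. We shall meet the following types of triples, consisting of a Lie algebra, an irreducible representation and a non-zero proper subspace.
\begin{center}
\begin{tabular}{c|c|c|l}
Type & Algebra & Module & Subspace\\ \hline
1 & $\so(k)$ & $\R^k$ & arbitrary\\
2 & $\su(k)$ & $\C^k$ & complex\\
3 & $\fu(k)$ & $\C^k$ & Lagrangian\\
4 & $\su(k)$ & $\C^k$ & Lagrangian\\
5 & $\fsp(k)$ & $\mathbb{H}^k$ & totally complex, of real dimension $2k$\\
6 & $\fg_2$ & $\R^7$ & associative or coassociative\\
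7 & $\spin(7)$ & $\R^8$ & Cayley\\
8 & $\fk$ & $\fp$ & $[\fk,v]$, as in Example~\ref{ex:R}, with $(\fs,\fk)$ of rank $\geq2$
\end{tabular}
\end{center}

\begin{theorem}\label{th:berger}
Let $f:M\to N$ be any isometric immersion.
\begin{enumerate}
\item There are splittings $V=V_0\oplus V_1\oplus\dots\oplus V_r$ into orthogonal $\sigma$-invariant subspaces and $\fg(f)=\fg^1\oplus\dots\oplus\fg^r$ into ideals, such that $\fg^i$ acts irreducibly on $V_i$ and trivially on the other summands. Each $V_i$ extends to a subbundle $\mathbb{V}_i\subset f^*TN$ which is parallel for both connections. We have $h=h_1+\dots+h_r$, where $h_i$ is a symmetric form on $TM\cap\mathbb{V}_i$ with values in $\mathbb{V}_i$.
\item For $i\geq1$, the triple $(\fg^i,V_i,W\cap V_i)$ is of one of the Types~1--8.
\item If it is of Type~8, then $h_i=\varphi_i\,b_i$, where $\varphi_i$ is a function and $b_i$ is the $\nabla^{sp}$-parallel tensor whose value at $o$ is the second fundamental form of the symmetric R-space. If $f$ is curvature invariant, then $\varphi_i$ is constant.
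\end{enumerate}
\end{theorem}

The groups of Types~1--7 are transitive on the unit sphere. Hence:

\begin{corollary}
Suppose that $f$ is curvature invariant (for example, that $N$ is a space form). If for no $i\geq1$ the group generated by $\fg^i$ is transitive on the unit sphere of $V_i$, then $f$ is parallel.
\end{corollary}

Theorem~\ref{th:berger} is proved in Section~\ref{s:reflection}. The key observation is that the symmetry of $h$ makes $\hh$ a \emph{weak curvature tensor} in the sense of Lorentzian holonomy theory. This allows us to apply the classification theorems of Leistner~\cite{Le} and Galaev~\cite{Ga}, recalled in Section~\ref{s:weak}, on which the proof depends in an essential way. The same observation yields Naitoh's theorem on symmetric submanifolds in higher rank (Remark~\ref{re:naitoh}). A related result, about the Lie algebra generated by a 3-form, is the skew-torsion holonomy theorem of Olmos--Reggiani~\cite{OR} and Nagy~\cite{Na}.

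\bigskip
Now let $N=\R^n$. We say that $f$ is \emph{full} if its image lies in no affine hyperplane. We call it \emph{decomposable} if there is a non-trivial orthogonal splitting $\R^n=V'\oplus V''$ with $T_pM=(T_pM\cap V')\oplus(T_pM\cap V'')$ for all $p$. Then $f$ is locally a product of two immersions, one of which may be a point.

\begin{theorem}\label{th:gauss}
Let $f:M^m\to\R^n$ be an indecomposable isometric immersion, with $0<m<n$ and $n\geq3$. The following are equivalent:
\begin{enumerate}
\item The Gau{\ss} image of $f$ lies in a totally geodesic submanifold of positive codimension of the Grassmannian $\mathrm{G}_m(\R^n)$.
\item $\fg(f)\neq\so(n)$.
\item $f$ is complex, Lagrangian, associative, coassociative or Cayley for some constant structure on $\R^n$ compatible with the metric, or $f(M)$ is similar to an open part of a symmetric R-space with $(\fs,\fk)$ of rank at least two.
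\end{enumerate}
\end{theorem}

The proof is given in Section~\ref{s:gauss}. The closest earlier results are those of Chen--Yamaguchi~\cite{CY} and Nikolayevsky~\cite{Ni}. They treat the case where the Gau{\ss} image is itself totally geodesic.

\bigskip
The conditions of Theorem~\ref{th:gauss} restrict the tangent spaces. For minimal submanifolds, a condition on the induced connection is enough. The holonomy Lie algebra $\hol^{sp}$ of $\nabla^{sp}$ is a subalgebra of $\hol(M)\oplus\hol(\bot f)$, and it projects onto both summands.

\begin{definition}
The tangent and the normal holonomy of $f$ are \emph{linked} if $\hol^{sp}\neq\hol(M)\oplus\hol(\bot f)$.
\end{definition}

\begin{theorem}\label{th:minimal}
Let $f:M^m\to\R^n$ be a full minimal isometric immersion, where $m\geq2$ and $\hol(M)$ acts irreducibly. The following are equivalent:
\begin{enumerate}
\item The tangent and the normal holonomy are linked.
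\item $\fg(f)\neq\so(n)$.
\item $f$ is complex, special Lagrangian, associative, coassociative or Cayley.
\end{enumerate}
For a minimal immersion of a manifold of dimension $m\geq3$ into a real hyperbolic space, the two holonomies are never linked.
\end{theorem}

Theorem~\ref{th:minimal} is proved in Section~\ref{s:minimal}. No completeness is assumed. Irreducibility is no restriction, since a minimal immersion of a Riemannian product into $\R^n$ is a product immersion~\cite{Ej}. In particular, \textbf{an irreducible minimal submanifold of $\R^n$ with linked holonomy is calibrated, and therefore minimizes volume.}

\begin{example}
McLean~\cite{Mc} identifies the normal bundle of a special Lagrangian submanifold with $TM$, and that of a coassociative submanifold with $\Lambda^2_+TM$. Theorem~\ref{th:minimal} contains a converse. Suppose that some non-flat parallel subbundle of $\bot f$ is isomorphic, with its connection, to a parallel subbundle of \emph{any} tensor bundle of $M$. Then $\hol^{sp}\cap\so(U)$ acts trivially on this subbundle, but $\hol(\bot f)$ does not. So the holonomies are linked and $f$ is calibrated.
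\end{example}

\begin{remark}
Theorem~\ref{th:minimal} does not carry over to spheres, where the Veronese embeddings are minimal and have linked holonomy. We do not classify linked holonomy in spheres or for non-minimal submanifolds.
\end{remark}

\section{Weak curvature tensors}\label{s:weak}
For a Euclidean vector space $V$ and a subalgebra $\fg\subset\so(V)$, let $\cP(\fg)$ be the space of linear maps $P:V\to\fg$ satisfying
\begin{equation}\label{eq:cyclic}
\g{P(u)v}{w}+\g{P(v)w}{u}+\g{P(w)u}{v}=0\qquad(u,v,w\in V).
\end{equation}
This space is a $\fg$-module. Hence the values of its elements span an ideal of $\fg$.

\begin{theorem}[Leistner~\cite{Le}]\label{th:leistner}
If $\fg$ is spanned by the values of the elements of $\cP(\fg)$, then $\fg$ is the holonomy algebra of a Riemannian manifold.
\end{theorem}

Such an algebra is a sum of ideals, each of which acts irreducibly on its own orthogonal summand of $V$ and trivially elsewhere. By Berger's theorem, each ideal is one of
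\[
\so(k),\quad\fu(k),\quad\su(k),\quad\fsp(k),\quad\fsp(k)\oplus\fsp(1),\quad\fg_2,\quad\spin(7),
\]
or else is the isotropy algebra $\fk\subset\so(\fp)$ of an irreducible symmetric space of compact type; see~\cite[Ch.~10]{Be}. The isotropy algebras which do not occur in the displayed list are called \emph{symmetric Berger algebras}.

\begin{theorem}[Alekseevskii~\cite{Al}, Galaev~\cite{Ga}]\label{th:galaev}\leavevmode
\begin{enumerate}
\item If $\fg$ is an irreducible Riemannian holonomy algebra other than $\so(k)$ and $\fu(k)$, then every algebraic curvature tensor with values in $\fg$ is Einstein.
\item Let $\fk\subset\so(\fp)$ be a symmetric Berger algebra. The algebraic curvature tensors with values in $\fk$ are the multiples of the bracket $\fp\times\fp\to\fk$, and $\cP(\fk)=\{\,[v,\cdot\,]\mid v\in\fp\,\}$.
\end{enumerate}
\end{theorem}

\begin{lemma}\label{le:rank2}
An irreducible Riemannian holonomy algebra which contains an endomorphism $X$ of rank two is $\so(k)$ or $\fu(k)$.
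\end{lemma}
\begin{proof}
The map $(u,v)\mapsto\g{Xu}{v}X$ is an algebraic curvature tensor whose Ricci tensor has rank two. If $\dim V\geq3$, apply Theorem~\ref{th:galaev}~(a). Otherwise the algebra is $\so(2)$.
\end{proof}

\section{Some algebraic properties of $\fg(f)$}\label{s:reflection}
Let $\cH$ be the set of linear maps $V\to\so(V)$ obtained as follows: at any point of $M$, extend $\hh$ by zero on the normal space, and transport it to $o$ along any curve by means of $\nabla^{sp}$. Every $P\in\cH$ satisfies
\begin{equation}\label{eq:H}
P|U=0,\qquad P(W)\subset\so(V)_-,\qquad P(x)y=P(y)x\quad(x,y\in W).
\end{equation}

\begin{lemma}\label{le:key}
The values of the elements of $\cH$ generate $\fg(f)$, and $\cH\subset\cP(\fg(f))$. Consequently, $\fg(f)$ is a Riemannian holonomy algebra normalized by $\sigma$.
\end{lemma}
\begin{proof}
By~\eqref{eq:GW}, the two connections induced on $\so(f^*TN)$ differ by $\ad\,\hh(x)$. So a bundle of Lie subalgebras which contains all $\hh(x)$ is parallel for one of them if and only if it is parallel for the other. For either connection, the parallel translates of the $\hh(x)$ generate the fibre of the smallest such parallel bundle. This proves the first assertion. As the generators lie in $\so(V)_-$, the reflection $\sigma$ normalizes $\fg(f)$.

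Let $P\in\cH$. The left hand side of~\eqref{eq:cyclic} is alternating. By~\eqref{eq:H}, it need only be evaluated on $x,y\in W$ and $\xi\in U$, where it equals
\[
\g{P(x)y}{\xi}+\g{P(y)\xi}{x}=\g{P(x)y-P(y)x}{\xi}=0.
\]
Thus $\cH\subset\cP(\fg(f))$. The ideal spanned by the values of $\cP(\fg(f))$ now contains a set of generators, so it is all of $\fg(f)$. Theorem~\ref{th:leistner} applies.
\end{proof}

\begin{proposition}\label{p:symmetric}
Let $\fk\subset\so(\fp)$ be a symmetric Berger algebra. Let $\fp=W\oplus U$ be an orthogonal splitting whose reflection $\sigma$ normalizes $\fk$, and let $0\neq P\in\cP(\fk)$ satisfy~\eqref{eq:H}. Then $P$ is unique up to a factor, and a multiple of $P$ equals $[v,\cdot\,]$, where $\ad(v)^3=-\ad(v)$ and $W=[\fk,v]$. Moreover, $P|W$ is injective, $\dim W\geq2$, and $(\fs,\fk)$ has rank at least two.
\end{proposition}
\begin{proof}
By Theorem~\ref{th:galaev}~(b), $\sigma$ maps the curvature tensor of the symmetric space to a multiple of itself. The factor is $1$, since the scalar curvature is preserved. So $\sigma$ and $\Ad(\sigma)$ define an involutive automorphism of $\fs=\fk\oplus\fp$, again denoted by $\sigma$, with fixed algebra $\fs^\sigma=\fk_+\oplus U$.

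By the same theorem, $P=[v,\cdot\,]$ for a unique $v\neq0$. Equation~\eqref{eq:H} gives $\sigma P(\sigma u)\sigma=P(u)$, hence $v\in U$. It also gives $[v,U]=0$. For $A\in\fk_+$ we have $[A,v]\in U$ and $\g{[A,v]}{U}=\g{A}{[v,U]}=0$ for an invariant inner product. Thus $v$ lies in the center of $\fs^\sigma$.

If $\fs$ is simple, then $(\fs,\fs^\sigma)$ is therefore a Hermitian symmetric pair. The center of $\fs^\sigma$ is one-dimensional, and a generator acts as a complex structure on the $(-1)$-eigenspace~\cite[Ch.~VIII]{He}. Otherwise $\fs$ is the sum of two simple ideals, which are exchanged by the Cartan involution $\theta$. They are not exchanged by $\sigma$, for then $\fs^\sigma$ would be simple. So $v=z-\theta z$, where $z$ is central in the fixed algebra of the first ideal, and the previous argument applies to $z$.

In both cases $v$ is unique up to a factor. After scaling, $\ad(v)^2=-\Id$ on $\fk_-\oplus W$ and $\ad(v)=0$ on $\fs^\sigma$. Hence $\ad(v)^3=-\ad(v)$ and $W=[\fk,v]$, the map $P|W$ is injective, and $U$ is the centralizer of $v$ in $\fp$. If $W$ or $U$ were one-dimensional, the non-zero values of $P$ would have rank two, contrary to Lemma~\ref{le:rank2}. Finally, $\dim U\geq2$ implies that the rank of $(\fs,\fk)$ is at least two.
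\end{proof}

\subsection{Proof of Theorem~\ref{th:berger}}
\begin{proof}[For Part~(a)]
Lemma~\ref{le:key} provides the splittings of $V$ and $\fg(f)$, apart from the $\sigma$-invariance. Let $P\in\cH$. Applying~\eqref{eq:cyclic} to $u\perp V_i$ and $v,w\in V_i$ shows that the $\fg^i$-component of $P(u)$ vanishes. Thus
\begin{equation}\label{eq:blocks}
P(V_0)=0\quad\text{and}\quad P(V_i)\subset\fg^i.
\end{equation}
The modules $V_1,\dots,V_r$ are pairwise inequivalent, so every isometry which normalizes $\fg(f)$ permutes them. Suppose that $\sigma V_i=V_j$ with $j\neq i$. Since $P\circ\sigma=-P$, we get $P(V_i)\subset\fg^i\cap\fg^j=0$ for all $P\in\cH$. Then $\fg^i=0$, which is absurd. So each $V_i$ is $\sigma$-invariant.

The holonomy group of $\nabla^{sp}$ is connected and normalizes $\fg(f)$, hence it preserves each $V_i$. The resulting $\nabla^{sp}$-parallel bundle $\mathbb{V}_i$ is invariant under all $\hh(x)$, and so it is $\nabla^N$-parallel. The splitting of $h$ follows from~\eqref{eq:blocks}.
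\end{proof}

\begin{proof}[For Part~(b)]
We consider one factor and omit the index $i$. Thus $\fg$ is irreducible and is generated by the values of maps $P\in\cP(\fg)$ which satisfy~\eqref{eq:H}. In particular, $\sigma\neq\pm\Id$. If $\fg=\so(V)$, we have Type~1. If $\fg$ is a symmetric Berger algebra, we have Type~8 by Proposition~\ref{p:symmetric}. Three cases remain.

\emph{$\fg=\fu(k)$ with $k\geq2$, or $\fg=\su(k)$ with $k\geq3$.} The centralizer of $\fg$ in $\so(V)$ is spanned by the complex structure $J$, so $\sigma J=\pm J\sigma$. For the minus sign, $W$ is Lagrangian (Types~3 and~4). For the plus sign, $W$ is complex. Then the elements of $\fg_-$ have complex trace zero, and since they generate $\fg$, we have Type~2.

\emph{$\fg=\fsp(k)$ with $k\geq1$, or $\fg=\fsp(k)\oplus\fsp(1)$ with $k\geq2$.} Here $\sigma$ normalizes $\fsp(k)$ and the quaternionic structure $\fsp(1)$. Let $I_1,I_2,I_3=I_1I_2$ denote a canonical basis of the latter. If $\sigma$ centralizes $\fsp(1)$, then $\fg_-\subset\fsp(k)$. The symmetric form $b(x,y):=P(x)y$ then commutes with each $I_a$ in each variable. This gives $I_1I_2\,b(x,y)=b(I_1x,I_2y)=I_2I_1\,b(x,y)$, so every $P$ vanishes, a contradiction. Therefore $\Ad(\sigma)$ is a rotation of $\fsp(1)$ by $\pi$, and we may assume $I_1W=W$ and $I_2W=U$.

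To obtain Type~5, we must exclude the summand $\fsp(1)$ for $k\geq2$. Write $P(x)=A_x+\alpha_2(x)I_2+\alpha_3(x)I_3$ with $A_x\in\fsp(k)$. For $x,y,z\in W$,
\[
\g{P(x)y}{I_2z}=\g{A_xy}{I_2z}+\alpha_2(x)\g{y}{z}-\alpha_3(x)\g{I_1y}{z}.
\]
The left hand side is symmetric in $x,y$, and the first two terms on the right are symmetric in $y,z$. Alternation yields $\alpha_3\wedge\g{I_1\cdot\,}{\cdot}=0$ on $W$. As $\dim W\geq4$, this forces $\alpha_3=0$. Likewise $\alpha_2=0$, and so $\fg=\fsp(k)$.

\emph{$\fg=\fg_2$ or $\fg=\spin(7)$.} All automorphisms of $\fg$ are inner, and its centralizer in $\mathrm{O}(V)$ is $\{\pm\Id\}$. So $\pm\sigma\in\mathrm{G}_2$, respectively $\sigma\in\mathrm{Spin}(7)$. Conjugate this involution into the maximal torus of $\mathrm{SU}(3)\subset\mathrm{G}_2$, respectively of $\mathrm{SU}(4)\subset\mathrm{Spin}(7)$. In the first case its eigenspaces are the associative plane $\R\oplus\C$ and the coassociative complement. In the second case they are complex planes in $\C^4$, which are Cayley. These are Types~6 and~7.
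\end{proof}

\begin{proof}[For Part~(c)]
By Proposition~\ref{p:symmetric}, the $\fg^i$-components of the elements of $\cH$ span the line $\R\,[v,\cdot\,]$. The holonomy group of $\nabla^{sp}$ preserves this line. Being connected and orthogonal, it acts trivially there. This gives $b_i$ and $\varphi_i$. If $f$ is curvature invariant, the Codazzi equation says
\[
d\varphi_i(x)\,b_i(y,\cdot)=d\varphi_i(y)\,b_i(x,\cdot).
\]
The map $y\mapsto b_i(y,\cdot)$ has rank at least two, so $d\varphi_i=0$.
\end{proof}

\begin{remark}\label{re:naitoh}
Let $N$ be an irreducible symmetric space of rank at least two, and let all tangent and normal spaces of $f$ be curvature invariant. Then the normal reflections preserve the parallel tensor $R^N$. By differentiation, $\hh(x)$ is a derivation of $R^N$, so $\fg(f)\subset\fk$. Proposition~\ref{p:symmetric} and the proof of Part~(c) show that $f$ is parallel, and that $h$ is zero or a multiple of the second fundamental form of a symmetric R-space. This is the higher rank part of Naitoh's theorem (see~\cite[Ch.~9]{BCO}), on which the computations of~\cite{J} for symmetric submanifolds are based.
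\end{remark}

\section{Proof of Theorem~\ref{th:gauss}}\label{s:gauss}
Here $V=\R^n$, and $\fg(f)$ is simply the Lie algebra generated by all $\hh(x)$. The tangent space of $\mathrm{G}_m(V)$ at $W$ is $\so(V)_-$, and similarly at the other points. With this identification, $\hh$ is the differential of the Gau{\ss} map.

The complete connected totally geodesic submanifolds through $W$ are the orbits $G'W$ of the connected groups $G'\subset\mathrm{SO}(V)$ whose Lie algebra $\fg'$ is normalized by $\sigma$. Since $\so(V)_-$ generates $\so(V)$, such an orbit has positive codimension if and only if $\fg'\neq\so(V)$.

\begin{lemma}\label{le:hull}
The Gau{\ss} image lies in $G'W$ if and only if $\fg(f)\subset\fg'$.
\end{lemma}
\begin{proof}
For $g\in G'$, the tangent space of $G'W$ at $gW$ is $\Ad(g)\fg'_-\subset\fg'$. This proves ``only if''. Conversely, let $\gamma$ be a curve starting at $o$. By~\eqref{eq:GW}, the $\nabla^{sp}$-parallel displacement $g(t)$ along $\gamma$ solves
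\begin{equation}\label{eq:ode}
\dot g=\hh(\dot\gamma)\,g,\qquad g(0)=\Id.
\end{equation}
If $\fg(f)\subset\fg'$, then $g(t)\in G'$, and $T_{\gamma(t)}M=g(t)W$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:gauss}]
Lemma~\ref{le:hull} gives (a)$\Leftrightarrow$(b). In Case~(c), the tangent spaces lie in one orbit of $\mathrm{U}(k)$, $\mathrm{G}_2$, $\mathrm{Spin}(7)$ or $K$, and this group is normalized by $\sigma$. Thus (c)$\Rightarrow$(a).

Assume~(b). As $f$ is indecomposable, $\fg(f)$ is irreducible, and by Theorem~\ref{th:berger} it is of one of the Types~2--8. For Types~2--7, Lemma~\ref{le:hull} shows that all tangent spaces are of the same kind as $W$, for one fixed structure on $\R^n$.

For Type~8 we have $h=\varphi\,b$ with a constant $\varphi\neq0$. In~\eqref{eq:ode} this means $\hh(\dot\gamma)=\varphi\,g\,[v,g^{-1}\dot\gamma]\,g^{-1}$. Since $[[v,x],v]=x$ for $x\in W$, it follows that $\dot g\,v=\varphi\,\dot\gamma$. Hence $\varphi\,\big(f(\gamma(t))-f(o)\big)+v=g(t)v\in\Ad(K)v$. This orbit has dimension $m$, which proves~(c).
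\end{proof}

\section{The split holonomy of a minimal submanifold\ldots}\label{s:minimal}
\textbf{In this section $f$ is minimal, $m\geq2$, and $N$ has constant curvature $c\leq0$. If $c=0$, we assume that $N=\R^n$, that $f$ is full and that $\hol(M)$ is irreducible.} In the flat case $M$ is not flat, so $\cH\neq\{0\}$.

We equip $\so(V)$ with the inner product $-\frac12\tr(AB)$. Then $\so(V)_-\cong W\otimes U$ isometrically. We write $(x\wedge y)z=\g{y}{z}x-\g{x}{z}y$; for orthonormal $x,y$ this \emph{plane rotation} has length one. The equations of Gau{\ss} and Ricci and the theorem of Ambrose and Singer show that
\begin{equation}\label{eq:AS}
\hol^{sp}\ \text{ is spanned by the elements }\ c\,x\wedge y-[P(x),P(y)]\quad(P\in\cH,\ x,y\in W).
\end{equation}
We also regard $P\in\cH$ as the tensor $b\in W\otimes W\otimes U$ with $b(x,y)=P(x)y$. It is symmetric and trace free in the first two factors. A subscript $(1)$, $(2)$ or $(3)$ indicates the factor on which an operator acts, and $(e_l)$ is an orthonormal basis of $W$.

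\begin{lemma}\label{le:trace}
Let $X\in\so(W)$ and $Y\in\so(U)$ be such that $X+Y\perp\hol^{sp}$. Then, for all $b\in\cH$,
\begin{equation}\label{eq:trace}
-\g{X_{(1)}(X_{(2)}+Y_{(3)})\,b}{b}=2c\,|X|^2.
\end{equation}
\end{lemma}
\begin{proof}
By~\eqref{eq:AS}, $\g{[X+Y,P(x)]}{P(y)}=c\,\g{X}{x\wedge y}$. Put $x=e_l$, $y=Xe_l$ and sum over $l$. On the left we obtain $-\g{(X_{(2)}+Y_{(3)})b}{X_{(1)}b}$. On the right we use $\sum_le_l\wedge Xe_l=-2X$.
\end{proof}

Contracting the Gau{\ss} equation in this way is the method by which Dajczer and Rodr\'{\i}guez~\cite{DR} showed that minimal K\"ahler submanifolds are pluriharmonic. It is a pointwise relative of Corlette's Bochner formula~\cite{Co}. The term involving $Y$ is what allows us to compare the two holonomies.

Let $\fa\subset\so(W)$ be a subalgebra with orthonormal basis $(X_i)$, and let $\rho$ be an orthogonal representation of $\fa$ on $F$. Define the symmetric operator
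\[
C^\fa_F:=-\sum_iX_i\otimes\rho(X_i)\quad\text{on }W\otimes F.
\]
We identify weights with elements of a maximal Abelian subalgebra of $\fa$ by means of the inner product. Expressing $C^\fa_F$ through Casimir operators gives the following standard fact.
\begin{itemize}
\item[$(*)$] On the tensor product of irreducible summands of $W_\C$ and $F_\C$ with highest weights $\lambda$ and $\mu$, the largest eigenvalue of $C^\fa_F$ is $\g{\lambda}{\mu}$. Its eigenspace is the Cartan component, i.e.\ the summand of highest weight $\lambda+\mu$.
\end{itemize}
A direct calculation shows that $C^{\so(W)}_W$ is the identity on trace free symmetric tensors.

\begin{proposition}\label{p:tangent}
If $c<0$, then $\hol(M)=\so(m)$. If $c=0$, then $\hol(M)$ is $\so(m)$ or $\fu(k)$, $m=2k$. If $c=0$ and $\hol(M)=\fu(k)$, $k\geq1$, with complex structure $J$, then $h(Jx,Jy)=-h(x,y)$.
\end{proposition}
\begin{proof}
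Put $\fa=\hol(M)$. Sum~\eqref{eq:trace}, with $Y=0$, over an orthonormal basis of $\fa^\bot\subset\so(W)$. This gives
\[
|b|^2-\g{(C^\fa_W\otimes\Id)\,b}{b}=2c\,\dim\fa^\bot\qquad(b\in\cH).
\]
The non-zero weights of $\fa$ on $W_\C$ are orthogonal projections of plane rotations, so they have length at most one. By~$(*)$, the left hand side is non-negative. This settles the case $c<0$.

If $c=0$, every $b\in\cH$ lies in the $1$-eigenspace of $C^\fa_W\otimes\Id$. Thus some weight has length one, which means that $\fa$ contains a plane rotation. Now use Lemma~\ref{le:rank2}. For $\fa=\fu(k)$, the $1$-eigenspace of $C^\fa_W$ is the sum of $\Sym^2\C^k$ and its conjugate, whence the last assertion.
\end{proof}

Let $\fl$ be the orthogonal complement of $(\hol^{sp}\cap\so(W))\oplus(\hol^{sp}\cap\so(U))$ in $\hol^{sp}$. It is an ideal, and it projects injectively onto an ideal of $\hol(M)$ and onto an ideal of $\hol(\bot f)$. The holonomies are linked if and only if $\fl\neq0$. In that case $\fl$ contains a simple ideal or is Abelian.

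\subsection{\ldots with a simple link}
Suppose that $\fl$ contains a simple ideal. This ideal is the graph $\{X+\rho(X)\mid X\in\fa\}$ of a faithful representation $\rho$ on $U$ of a simple ideal $\fa\subset\hol(M)$. By Proposition~\ref{p:tangent}, there are two possibilities for $\fa$ and for a highest weight $\lambda\in\fa$ of $W_\C$:
\begin{itemize}
\item $\fa=\so(m)$ with $m=3$ or $m\geq5$, and $\lambda$ is a plane rotation;
\item $\fa=\su(k)$ with $m=2k\geq4$, and $\lambda=\mathrm{i}\,\big(\mathrm{diag}(1,0,\dots,0)-\frac1k\Id\big)$.
\end{itemize}
The second case includes the two simple ideals of $\so(4)$. Let $w$ be the largest eigenvalue of $-\mathrm{i}\rho(\lambda)$ on $U_\C$. Let $s:=|\rho(\lambda)|^2$; this is the sum of the squares of the positive eigenvalues, counted with multiplicity. Finally, let $U'\subset U$ be the orthogonal complement of the vectors annihilated by $\rho(\fa)$.

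\begin{lemma}\label{le:weights}
We have $s\geq w$. If equality holds, then either $U'\cong W$ as real $\fa$-modules, or $\fa\cong\su(2)$ and $U'$ is one of the irreducible modules $\R^3$, $\R^4$.
\end{lemma}
\begin{proof}
Assume $s\leq w$, and let $d$ be the multiplicity of $w$. Then $dw\leq1$. If $w=1$, then $d=1$ and there is no other positive eigenvalue. Note that $\rho(\lambda)$ has a positive eigenvalue (after multiplication by $-\mathrm{i}$) on each non-trivial summand of $U_\C$. We show that $U'$ is one of the modules named, and for these $s=w$.

\emph{$\fa\cong\su(2)$.} For both $m=3$ and $m=4$, the eigenvalues on the module of spin $l$ are $l,l-1,\dots,-l$. So either $w=1$ and $U'=\R^3$, or $w=\frac12$, $d=2$ and $U'=\R^4$.

\emph{$\fa=\so(m)$, $m\geq5$.} Again $w\in\{\frac12,1\}$. If $w=\frac12$, all eigenvalues on $U'_\C$ are $\pm\frac12$. Then $\dim U'=2d\leq4$, and $\rho$ cannot be faithful. If $w=1$, then $U'_\C$ is irreducible with highest weight $(1,\mu_2,\dots)$. Here $\mu_2=0$, since otherwise the Weyl group produces a second weight with first coordinate~$1$. Thus $U'\cong W$.

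\emph{$\fa=\su(k)$, $k\geq3$.} Choose a summand of $U_\C$ whose highest weight $\mu_1\geq\dots\geq\mu_k$, normalized by $\sum\mu_a=0$, has $\mu_1=w$. All $\mu_a$ are eigenvalues and the spectrum is symmetric, so $\mu_k\geq-w$. If $w=1$, then $d=1$ forces $\mu_2=\dots=\mu_k=-1/(k-1)$, and $\mu_1-\mu_2$ is not an integer. So $w<1$, and therefore $\mu_1-\mu_k=1$.

Hence the summand is $\Lambda^r\C^k$, with $w=1-r/k$ and $\mu_k=-r/k$. It follows that $r\leq k/2$, $w\geq\frac12$ and $\binom{k-1}{r-1}\leq d\leq2$. This leaves $r=1$. Now $\C^k$ and its conjugate contribute $(1-\frac1k)^2+\frac{k-1}{k^2}=w$ to $s$. So there is no further non-trivial summand, and $U'\cong W$.
\end{proof}

\begin{proposition}\label{p:simple}
If $\fl$ contains a simple ideal, then $c=0$ and $\fg(f)\neq\so(V)$.
\end{proposition}
\begin{proof}
Since $\fa$ is simple, $|\rho(X)|^2=j\,|X|^2$ on $\fa$ for some $j>0$. In particular $s=j\,|\lambda|^2$. For $X\in\fa$, the element $X-\rho(X)/j$ is orthogonal to the graph of $\rho$. It is also orthogonal to the complementary ideal of $\hol^{sp}$, because that ideal commutes with $\fa=[\fa,\fa]$ and with $\rho(\fa)$. So Lemma~\ref{le:trace} applies to it.

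We have $(C^\fa_W\otimes\Id)\,b=|\lambda|^2b$ for all $b\in\cH$, since in its first two factors $b$ lies in the Cartan component of weight $2\lambda$ and its conjugate. For $\fa=\so(m)$ and for $\su(2)\subset\so(4)$ this holds for all trace free symmetric tensors. For $\su(k)\subset\hol(M)=\fu(k)$ it is the last assertion of Proposition~\ref{p:tangent}. Sum~\eqref{eq:trace} over an orthonormal basis of $\fa$ and multiply by $j$. Using the symmetry of $b$, we obtain
\begin{equation}\label{eq:main}
\sum_l\big\langle(s-C^\fa_U)\,P(e_l),\,P(e_l)\big\rangle=2cj\,\dim\fa\qquad(P\in\cH).
\end{equation}
By~$(*)$, the largest eigenvalue of $C^\fa_U$ is $w$. (If $W_\C$ has two summands, complex conjugation exchanges their contributions.) So Lemma~\ref{le:weights} makes the left hand side of~\eqref{eq:main} non-negative. We conclude that $c=0$ and $s=w$, and that all $P\in\cH$ take values in the $w$-eigenspace $\fm\subset W\otimes U'$ of $C^\fa_U$. By Lemma~\ref{le:weights} and~$(*)$, the possibilities are as follows.
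\begin{center}
\begin{tabular}{c|c|c|c}
$\fa$ & $(W,U')$ & $\fm$ & Model\\ \hline
$\so(m)$ & $(\R^m,\R^m)$ & $\Sym^2_0\R^m$ & $\su(m)$, Type~4\\
$\su(k)$, $k\geq3$ & $(\C^k,\C^k)$ & $\Sym^2\C^k$ & $\fsp(k)$, Type~5\\
$\su(2)$ & $(\R^3,\R^4)$, $(\R^4,\R^3)$ & spin $3/2$, dimension $8$ & $\fg_2$, Type~6\\
$\su(2)$ & $(\R^4,\R^4)$ & spin $1$, dimension $12$ & $\spin(7)$, Type~7
\end{tabular}
\end{center}
In each row, $\fm$ is a full isotypic component of the real $\fa$-module $W\otimes U'$. The even part of the model contains a copy of $\fa$ which acts on the subspace and its complement as on $W$ and $U'$, and the odd part of the model is this same isotypic component. For the first two rows, this is read off from $\su(m)=\so(m)\oplus\Sym^2_0\R^m$ and $\fsp(k)=\fu(k)\oplus\Sym^2\C^k$. For the others, let $E_a$ be the two-dimensional module of the $a$-th ideal $\su(2)$ of the even part, and take $\fa$ to be the first ideal. After complexification one has (cf.~\cite{HL,Mc})
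\begin{align*}
\C^7&=\Sym^2E_1\oplus(E_1\otimes E_2),&(\fg_2)_-&=\Sym^3E_1\otimes E_2,\\
\C^8&=(E_1\otimes E_2)\oplus(E_1\otimes E_3),&\spin(7)_-&=\Sym^2E_1\otimes E_2\otimes E_3.
\end{align*}
Isometric $\fa$-isomorphisms of $W$ and $U'$ with the model spaces therefore carry $\fm$ onto the odd part of the model. By Lemma~\ref{le:key}, $\fg(f)$ is contained in a copy of the model, and this is a proper subalgebra of $\so(V)$.
\end{proof}

\subsection{\ldots with an Abelian link}
Now let $c=0$, and let $\fl\neq0$ be Abelian. The weights of $\fl$ on $U$ are not subject to any integrality condition, so a different argument is needed.

By Proposition~\ref{p:tangent}, $\hol(M)=\fu(k)$ with $k\geq1$, all shape operators anticommute with $J$, and $\fl=\R\,(J+Y_0)$ with $Y_0\neq0$ central in $\hol(\bot f)$. Put $Y:=-|J|^2|Y_0|^{-2}\,Y_0$. Then $J+Y\perp\hol^{sp}$, and $J$ and $Y$ extend to parallel endomorphisms of $TM$ and $\bot f$. By~\eqref{eq:AS}, at every point
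\begin{equation}\label{eq:link}
\sum_l\g{Yh(x,e_l)-h(x,Je_l)}{h(y,e_l)}=0.
\end{equation}
For a subbundle $F$ of $\bot f$ or of its complexification, $h^F$ denotes the $F$-component of $h$.

\begin{lemma}\label{le:local}
Let $F\subset\bot f$ be a parallel $Y$-invariant subbundle over an open subset of $M$. Then~\eqref{eq:link} also holds for $h^F$.
\end{lemma}
\begin{proof}
For an orthonormal basis $(\xi_a)$ of a fibre of $F$, put
\[
A_F:=\sum_aS_{\xi_a}^2,\qquad B_F:=-J\sum_aS_{Y\xi_a}S_{\xi_a}.
\]
Equation~\eqref{eq:link} for $h^F$ means $A_F=B_F$. With $F':=F^\bot$, we know that $A_F+A_{F'}=B_F+B_{F'}$.

Let $\eta\in F'$. By the Ricci equation, $S_\eta$ commutes with the shape operators of $F$. So it commutes with $A_F$ and anticommutes with $B_F$, and hence $\tr(B_FA_FS_\eta^2)=0$. Thus $\tr(B_FA_FA_{F'})=0$, and the same holds with $F$ and $F'$ exchanged. It follows that $\tr\big((A_F+A_{F'})A_FA_{F'}\big)=0$. Since $A_F$ and $A_{F'}$ are commuting positive semidefinite operators, their images are orthogonal. The image of $A_F$ is $J$-invariant and contains that of $B_F$, and likewise for $F'$. Therefore $A_F-B_F=B_{F'}-A_{F'}$ vanishes.
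\end{proof}

\begin{proposition}\label{p:abelian}
If $c=0$ and $\fl\neq0$ is Abelian, then $f$ is complex.
\end{proposition}
\begin{proof}
We extend all tensors complex multilinearly. Let $T'$ and $T''$ be the eigenbundles of $J$ for $\mathrm{i}$ and $-\mathrm{i}$; then $h(T',T'')=0$. Let $E_q$ be the eigenbundle of $Y$ for $\mathrm{i}q$. It is parallel, $\bar E_q=E_{-q}$, and it is isotropic if $q\neq0$.

Apply Lemma~\ref{le:local} with $x\in T'$ and $y=\bar x$. For $F=\ker Y$ we get $h^{E_0}=0$. For a parallel subbundle $E\subset E_q$ over an open set, with $q>0$, we take $F_\C=E\oplus\bar E$ and get
\begin{equation}\label{eq:q}
(q-1)\,|h^E(x,\cdot)|^2=(q+1)\,|h^{\bar E}(x,\cdot)|^2\qquad(x\in T').
\end{equation}
If $q<1$, both norms vanish. If $q=1$, the second one vanishes. We claim that both vanish for $q>1$ as well. Suppose not. Among all open sets and all parallel $E\subset E_q$ over them with $h^E\neq0$, choose $E$ of least rank.

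\emph{First step: $E$ is a line bundle.} By~\eqref{eq:q}, $h^E$ and $h^{\bar E}$ have the same null space $\Delta$ in $T'$. We pass to a simply connected open set on which $\Delta$ has constant codimension $d\geq1$, and we identify $T'/\Delta$ with the Hermitian complement $D$ of $\Delta$. Call a section \emph{holomorphic} if its covariant derivatives in the directions of $T''$ vanish. By the Codazzi equation and $h(T',T'')=0$, the restrictions of $h^E$ and $h^{\bar E}$ to $T'\times T'$ are holomorphic. So these derivatives preserve $\Delta$, and the determinants on $T'/\Delta$ are holomorphic sections
\[
\delta\ \text{ of }\ (\Lambda^dD^*)^{\otimes2}\otimes\Sym^dE,\qquad
\delta'\ \text{ of }\ (\Lambda^dD^*)^{\otimes2}\otimes\Sym^d\bar E.
\]
Regard elements of $\Sym^dE$ as polynomials on $\bar E\cong E^*$. For $\xi\in\bar E$, the operator $S_\xi$ exchanges $D$ and $\bar D$. In suitable bases,
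\[
\delta(\xi)=\det(S_\xi:D\to\bar D)\quad\text{and}\quad\bar\delta'(\xi)=\det(S_\xi:\bar D\to D).
\]
Since $\bar E$ is parallel and isotropic, these operators commute, by the Ricci equation. They have no common kernel in $D\oplus\bar D$. Simultaneous triangularization therefore shows that $\delta\,\bar\delta'$ is, up to sign, a product of non-zero linear forms, namely of the joint eigenvalues. Moreover, $S_\xi S_\eta=S_\eta S_\xi$ gives $\bar\delta'(\xi)\,\delta(\eta)=\bar\delta'(\eta)\,\delta(\xi)$.

Thus $\delta$ and $\bar\delta'$ define the same line subbundle of $\Sym^dE$. It is preserved by differentiation along $T''$ because of $\delta$, and along $T'$ because of $\bar\delta'$. Hence it is parallel. Its generators have only finitely many linear factors up to scale, so each factor spans a parallel line bundle $L\subset E$. If $\varepsilon$ spans a fibre of $L$, then $S_{\bar\varepsilon}$ has an eigenvalue which is a non-zero multiple of $\g{\varepsilon}{\bar\varepsilon}$. So $h^L\neq0$, and $E=L$ by the choice of $E$.

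\emph{Second step: the contradiction.} Now $\delta/\delta'$ is a holomorphic section of $E^{\otimes2d}$ without zeros. By~\eqref{eq:q} it has constant length, and so it is parallel. Thus $E$ is flat. On the other hand, for a unit vector $\varepsilon\in E$ and $0\neq x\in D$, the Ricci equation and~\eqref{eq:q} give
\[
\g{R^\bot(x,\bar x)\varepsilon}{\bar\varepsilon}=|h^E(x,\cdot)|^2-|h^{\bar E}(x,\cdot)|^2\neq0.
\]
This proves the claim.

We have shown that $h(T',T')\subset E_1$, i.e.\ $h(x,Jy)=Yh(x,y)$. Let $F$ be the real bundle with $F_\C=E_1\oplus\bar E_1$. By~\eqref{eq:GW}, $TM\oplus F$ is a constant subspace of $\R^n$, and fullness gives $F=\bot f$. So $J+Y$ is an orthogonal complex structure. It is $\nabla^{sp}$-parallel and commutes with all $\hh(x)$, hence it is constant. It preserves $TM$, so $f$ is complex.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:minimal}]
Let $N=\R^n$. Since $f$ is full and $M$ is irreducible, $f$ is indecomposable and $2\leq m<n$. So Theorem~\ref{th:gauss} applies. Together with Propositions~\ref{p:simple} and~\ref{p:abelian}, it gives (a)$\Rightarrow$(b).

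For (b)$\Rightarrow$(c): A symmetric R-space lies in a sphere, so no open part of it is minimal in $\R^n$. A connected minimal Lagrangian submanifold of $\C^k$ is special Lagrangian for a suitable phase~\cite[Sec.~III.2]{HL}. Now use Theorem~\ref{th:gauss}.

For (c)$\Rightarrow$(a): By Lemma~\ref{le:hull}, $\fg(f)$ is contained in $\su(k)$, $\fg_2$ or $\spin(7)$. By~\eqref{eq:AS}, so is $\hol^{sp}$. Hence $\hol^{sp}$ contains no plane rotation (Lemma~\ref{le:rank2}), whereas $\hol(M)$ does (Proposition~\ref{p:tangent}). So the holonomies are linked.

Finally, let $c<0$ and $m\geq3$. Then $\hol(M)=\so(m)$ is semisimple, so a non-zero $\fl$ would contain a simple ideal. Proposition~\ref{p:simple} excludes this.
\end{proof}

\begin{thebibliography}{CDO}
\bibitem[Al]{Al} D.~V.~Alekseevskii, \emph{Riemannian spaces with exceptional holonomy groups}, Funct. Anal. Appl. 2 (1968), 97--105.
\bibitem[BCO]{BCO} J.~Berndt, S.~Console, C.~Olmos, \emph{Submanifolds and Holonomy}, Chapman \& Hall/CRC, 2003.
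\bibitem[Be]{Be} A.~L.~Besse, \emph{Einstein Manifolds}, Springer, 1987.
\bibitem[CY]{CY} B.-Y.~Chen, S.~Yamaguchi, \emph{Submanifolds with totally geodesic Gauss image}, Geom. Dedicata 15 (1984), 313--322.
\bibitem[CDO]{CDO} S.~Console, A.~J.~Di Scala, C.~Olmos, \emph{A Berger type normal holonomy theorem for complex submanifolds}, Math. Ann. 351 (2011), 187--214.
\bibitem[Co]{Co} K.~Corlette, \emph{Archimedean superrigidity and hyperbolic geometry}, Ann. of Math. 135 (1992), 165--182.
\bibitem[DR]{DR} M.~Dajczer, L.~Rodr\'{\i}guez, \emph{Rigidity of real Kaehler submanifolds}, Duke Math. J. 53 (1986), 211--220.
\bibitem[Ej]{Ej} N.~Ejiri, \emph{Minimal immersions of Riemannian products into real space forms}, Tokyo J. Math. 2 (1979), 63--70.
\bibitem[Fe]{Fe} D.~Ferus, \emph{Symmetric submanifolds of Euclidean space}, Math. Ann. 247 (1980), 81--93.
\bibitem[Ga]{Ga} A.~S.~Galaev, \emph{One component of the curvature tensor of a Lorentzian manifold}, J. Geom. Phys. 60 (2010), 962--971; arXiv:1001.4441.
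\bibitem[HL]{HL} R.~Harvey, H.~B.~Lawson, \emph{Calibrated geometries}, Acta Math. 148 (1982), 47--157.
\bibitem[He]{He} S.~Helgason, \emph{Differential Geometry, Lie Groups, and Symmetric Spaces}, Academic Press, 1978.
\bibitem[J]{J} T.~Jentsch, \emph{The extrinsic holonomy Lie algebra of a parallel submanifold}, arXiv:0904.2611.
\bibitem[Le]{Le} T.~Leistner, \emph{On the classification of Lorentzian holonomy groups}, J. Differential Geom. 76 (2007), 423--484.
\bibitem[Mc]{Mc} R.~C.~McLean, \emph{Deformations of calibrated submanifolds}, Comm. Anal. Geom. 6 (1998), 705--747.
\bibitem[Na]{Na} P.-A.~Nagy, \emph{Prolongations of Lie algebras and applications}, arXiv:0712.1398.
\bibitem[Ni]{Ni} Yu.~A.~Nikolayevsky, \emph{Classification of multidimensional submanifolds in Euclidean space with a totally geodesic Gauss image}, Russian Acad. Sci. Sb. Math. 76 (1993), 225--246.
\bibitem[Ol]{Ol} C.~Olmos, \emph{The normal holonomy group}, Proc. Amer. Math. Soc. 110 (1990), 813--818.
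\bibitem[OR]{OR} C.~Olmos, S.~Reggiani, \emph{The skew-torsion holonomy theorem and naturally reductive spaces}, J. Reine Angew. Math. 664 (2012), 29--53.
\end{thebibliography}
\end{document}
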